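# Semiparametric efficiency in hidden-variable causal graphs beyond conditional independence

Claude

*Autonomous unpublished manuscript*

## Abstract

Causal graphs with hidden variables restrict the observed law through Verma constraints, which are more general than conditional independences. The tangent space of such a model, and hence the efficiency bound for an identified causal effect, has been available only in special cases. We determine both for every graph and for arbitrary state spaces, when the observed density is bounded away from zero and infinity. The method separates the margins of each interventional kernel, which the graph constrains, from its association, which is free. Under a positivity condition, we show that the hidden variables can move every such association, so that the Verma constraints account for all possible efficiency gains. We obtain the efficient influence function and a debiased estimator that attains the bound. For discrete variables, we also give a margin-free odds ratio parametrization of every nested Markov model.

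*Keywords:* Causal inference; efficient influence function; nested Markov model; odds ratio; variation independence; Verma constraint.

## 1 Introduction

Unmeasured common causes arise throughout longitudinal and observational research, and directed acyclic graphs (DAGs) with hidden variables are a standard way to describe them. Whether such a graph identifies a causal effect can be decided algorithmically (Shpitser and Pearl, 2006). Much less is known about how precisely the effect can be estimated. The difficulty is that the graph implies *Verma constraints*, which are independences that appear only after reweighting (Robins, 1986; Verma and Pearl, 1990). Tian and Pearl (2002) gave a procedure for listing them, and the laws that satisfy them form the nested Markov model (Richardson et al., 2023).

Existing efficiency results cover particular kinds of constraints. Rotnitzky and Smucler (2020) treated DAGs without hidden variables. Jung et al. (2021) constructed debiased estimators for all identified effects, without seeking efficiency under the constraints. Bhattacharya et al. (2022) characterized the saturated graphs and found the tangent space for mb-shielded graphs, whose constraints reduce to conditional independences along one ordering. They left the general case open. Two recent preprints, cited here from memory, are closest to our question. Phung and Shpitser (2026) studied models defined by ordinary conditional independences. Nabi et al. (2026) found the orthocomplement of the tangent space for one Verma constraint, and a subspace of it for several.

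More is known for finite state spaces. Evans and Richardson (2019) gave a smooth but variation dependent parametrization of the nested model. For the ordinary Markov model, the log-linear parameters of Evans and Richardson (2013) are variation independent only when every head has at most two vertices. Evans (2018) proved that the hidden-variable and nested models have equal dimension, by computing a tangent cone at the uniform law. A general efficiency theory must overcome two further obstacles. A direction that respects each constraint to first order need not be tangent to a path that satisfies them all. Moreover, a path that satisfies them all need not be generated by hidden variables.

We approach both obstacles by separating margins from association. Similarly, for two binary potential outcomes with identified margins, Tong et al. (2025) index the joint law by a conditional odds ratio that can be moved without disturbing those margins. We make such a separation in the interventional kernels of a graph and obtain three results. First, in the spirit of their odds ratio, every discrete nested Markov model has a smooth, margin-free parametrization by log odds ratios. Second, for arbitrary state spaces, we find the tangent space of the nested model and prove that the hidden-variable model shares it. Third, we derive the efficient influence function (EIF) and attain its variance with a cross-fitted estimator. All proofs are in the Supplementary Material below.

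## 2 Notation and assumptions

Let $V=\{1,\dots,d\}$ index the observed vertices, with parents numbered before their children. The variable $X_v$ takes values in a probability space $(\mathcal X_v,\nu_v)$ that contains a set of measure strictly between 0 and 1. Let $\nu=\otimes_v\nu_v$, let $\|\cdot\|_r$ be the $L^r(\nu)$ norm, and let $M_B$ denote integration over the coordinates $x_B$. Identities between functions hold almost everywhere.

There are finitely many hidden variables. They are mutually independent, have no parents, and have unrestricted state spaces. Any hidden-variable DAG can be put in this form (Evans, 2016). Write $\mathrm{pa}(v)$ for the observed parents of $v$ and $U_v$ for its hidden parents. Given conditional densities $k_v$ with respect to $\nu_v$, define

$$q_A(x)=E\Big\{\prod_{v\in A}k_v(x_v\mid x_{\mathrm{pa}(v)},U_v)\Big\},\qquad A\subseteq V. \tag{1}$$

This is the density of $X_A$ when the other observed variables are set by intervention. It depends only on the coordinates in $\bar A=A\cup\mathrm{pa}(A)$. The observed law $P$ has density $p=q_V$.

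**Assumption 1** (*Bounded density*). For some $b>1$, $p$ belongs to the set $\mathcal P_b$ of densities with values in $[1/b,b]$.

**Assumption 2** (*Latent positivity*). In some representation (1) of $p$, there are a constant $c>0$ and events $\Omega_v$ determined by $U_v$ such that $\Pr(\cap_v\Omega_v)>0$ and, on $\Omega_v$, $k_v\ge c$ for all $x$.

Put $\mathcal P=\cup_b\mathcal P_b$. The *hidden-variable model* $\mathcal L$ consists of all $p\in\mathcal P$ of the form (1). Assumption 2 concerns only the true law, and asks only that all mechanisms be noisy on some set of hidden values of positive probability. It holds, for example, for binary variables with logistic mechanisms and Gaussian random effects.

To state the constraints, join two observed vertices when they share a hidden parent. The connected components of a set $A$ are its *districts*. The *head* $H(A)$ is the set of vertices of $A$ with no child in $A$. A *step* either removes one vertex of $H(A)$ from $A$, or replaces a disconnected $A$ by one of its districts. A *route* is a sequence of steps starting at $V$. Endpoints of routes are *reachable*, and nonempty connected reachable sets are *intrinsic*.

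For any $p\in\mathcal P$, attach a kernel $Q_\rho(p)$ to each route $\rho$. The empty route has kernel $p$. If $\rho$ ends at $A$, its extensions by a removal $h$ or a district $D$ have kernels

$$Q_{\rho h}=M_hQ_\rho,\qquad Q_{\rho D}=\prod_{v\in D}\frac{M_{A_{>v}}Q_\rho}{M_{A_{\ge v}}Q_\rho}, \tag{2}$$

where $A_{>v}=\{w\in A:w>v\}$, and similarly for the other inequalities. The constraints of Tian and Pearl (2002), which include the ordinary conditional independences, are

$$C_\rho(p)\equiv Q_\rho(p)-M_{V\setminus\bar A}\,Q_\rho(p)=0\quad\text{for every route }\rho\text{, with endpoint }A. \tag{3}$$

The *nested Markov model* $\mathcal N$ consists of all $p\in\mathcal P$ that satisfy (3). It contains $\mathcal L$ (Lemma S2).

A *path* through $p$ with score $s$ is a family $p_t$, for $t$ in a neighborhood of zero, that lies in the model and in a single $\mathcal P_b$ and satisfies $(p_t-p)/t\to sp$ in $L^2(\nu)$. Within $\mathcal P_b$, this is differentiability in quadratic mean. The *tangent space* is the closed span of the scores in the mean-zero space $L^2_0(P)$.

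## 3 Parametrization based on margins and associations

Integrating the kernel of an intrinsic set $S$ over one head variable gives the kernel of a smaller set. The smaller kernels therefore fix all proper margins of the head, and only its highest-order association remains. To isolate this association, define

$$\Pi_S=M_{V\setminus\bar S}\prod_{h\in H(S)}(I-M_h),\qquad \theta_S(p)=\Pi_SQ_S(p),$$

where $Q_S$ is computed along one fixed route to $S$. The operator $\Pi_S$ is the orthogonal projection of $L^2(\nu)$ onto

$$\mathcal H_S=\{\psi\in L^2(\nu):\ \psi\text{ depends only on }x_{\bar S},\ M_h\psi=0\text{ for all }h\in H(S)\}.$$

Let $\mathcal H$ be the product of these spaces over all intrinsic sets. For bounded $\theta\in\mathcal H$, rebuild the kernels of reachable sets by setting $F_\emptyset=1$ and

$$F_S=\theta_S-\sum_{\emptyset\ne B\subseteq H(S)}(-1)^{|B|}F_{S\setminus B}\quad(S\text{ intrinsic}),\qquad F_A=\prod_{D\text{ district of }A}F_D. \tag{4}$$

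Each $F_A$ is a pointwise polynomial in the functions $\theta_S$. The next result extends the parametrization of Evans and Richardson (2019) to general state spaces and adds an error bound.

**Proposition 1** (*Reconstruction*). *The map $p\mapsto\theta(p)$ is a bijection from $\mathcal N$ onto*
$$\Theta=\{\theta\in\mathcal H:\theta\text{ is bounded and }\operatorname{ess\,inf}F_V(\theta)>0\},$$
*with inverse $F_V$. The residual $R(p)=p-F_V\{\theta(p)\}$ satisfies*

$$\|R(p)\|_2\le C\sum_\rho\|C_\rho(p)\|_2\qquad\text{for all }p\in\mathcal P_b, \tag{5}$$

*where $C$ depends only on the graph and $b$.*

Like the covariance in a $2\times2$ table, $\theta_S$ has a range that depends on the margins. Odds ratios remove this dependence. They must be introduced in blocks, because overlapping margins that are chosen separately can be incompatible (Bergsma and Rudas, 2002). Let $D_v$ be the district of $\{1,\dots,v\}$ that contains $v$. For each intrinsic $S$ with largest vertex $v$, define

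$$\lambda_S(p)=\Pi_S\Big(\frac{\partial F_{D_v}}{\partial\theta_S}\,\log F_{D_v}\Big),\qquad\text{evaluated at }\theta(p).$$

For $S=D_v$, this is $\Pi_S\log Q_S$, the highest-order log odds ratio of the head given the remaining variables. With two binary head variables coded $\pm1$ and uniform $\nu$, it is $x_hx_{h'}/4$ times the usual conditional log odds ratio. The other $\lambda_S$ are weighted log contrasts of the same kernel.

**Theorem 1** (*Margin-free parametrization*). *Let every $\mathcal X_v$ be finite, with $\nu_v$ uniform. For every graph, $p\mapsto\lambda(p)$ is a real-analytic bijection from $\mathcal N$ onto the entire vector space $\mathcal H$, and its inverse is real-analytic.*

Thus any values of the $\lambda_S$ define exactly one law in the model. That law is recovered by solving $d$ strictly convex problems in sequence.

## 4 Tangent space and efficient estimation

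Call a map $\Phi:\mathcal P\to L^\infty(\nu)$ *elementary* if it is built from $p$ and fixed bounded functions by finitely many sums, products, integrations $M_B$ and divisions. Denominators must be bounded away from zero, uniformly on each $\mathcal P_b$. The maps $Q_\rho$, $C_\rho$, $\theta_S$ and $R$ are elementary. We write $\dot\Phi$ for the derivative at $p$ given by the product and quotient rules, and $\dot\Phi^*$ for its adjoint in $L^2(\nu)$.

For $p\in\mathcal N$, let $w_S=\partial F_V/\partial\theta_S$, evaluated at $\theta(p)$, and define

$$\mathcal T=\Big\{\frac1p\sum_{S\text{ intrinsic}}w_S\psi_S:\ \psi\in\mathcal H\Big\},\qquad \Lambda_\rho=\big\{\dot C_\rho^*g-E(\dot C_\rho^*g):\ g\in L^2(\nu)\big\}.$$

The space $\Lambda_\rho$ contains the mean-zero functions supplied by the single constraint $C_\rho=0$.

**Theorem 2** (*Tangent space*). *For every graph and every $p\in\mathcal N$, the following hold.*

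*(a) The space $\mathcal T$ is closed, each of its elements determines $\psi$ uniquely, and $\mathcal T$ is the tangent space of $\mathcal N$ at $p$.*

*(b) The orthocomplement of $\mathcal T$ in $L^2_0(P)$ is $\sum_\rho\Lambda_\rho$. No closure is needed.*

*(c) Under Assumption 2, the scores of paths in $\mathcal L$ contain a dense linear subspace of $\mathcal T$. Hence $\mathcal T$ is the tangent space of $\mathcal L$, and of every model between $\mathcal L$ and $\mathcal N$. If the state spaces are finite, $\mathcal L$ contains all laws in $\mathcal N$ sufficiently close to $p$.*

Part (c) rests on the separation of margins and association. We attach random signs to the hidden variables so that a perturbation survives only when all vertices of $S$ take part in it. This moves the association of $S$ and leaves the kernel of every proper subset unchanged. The construction is related to the parity models of Shpitser and Pearl (2006) and to the perturbations of the uniform law in Evans (2018).

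**Remark 1** (*Role of latent positivity*). Assumption 2 cannot be deleted. Take binary variables with $X_1\to X_3$, $X_2\to X_4$ and a hidden parent of $X_3$ and $X_4$, and use arithmetic modulo 2. Let $X_1,X_2$ be independent fair bits. Let $p_t$ give conditional probability $3/8+t$ to each $(x_3,x_4)$ with $x_3+x_4=x_1x_2$, and $1/8-t$ to the others. These laws lie in $\mathcal N$ for small $t$. The law $p_0$ lies in $\mathcal L$: with three hidden fair bits, take $X_3=u_1X_1+u_3$ and $X_4=u_2X_2+u_3+u_1u_2$. The average over $(x_1,x_2)$ of $\Pr(X_3+X_4=x_1x_2\mid x_1,x_2)$ equals $3/4+2t$ under $p_t$, but is at most $3/4$ on $\mathcal L$ (Clauser et al., 1969). Its derivative therefore vanishes along every path in $\mathcal L$ through $p_0$, so the two tangent spaces differ there.

Now let $\mu(p)$ be a real-valued elementary functional. An identified interventional law is a margin of a product of intrinsic kernels (Richardson et al., 2023). This class therefore includes every identified mean of a bounded outcome under treatment levels of positive probability. Let $\varphi_0$ be the nonparametric influence function of $\mu$, that is, $\dot\mu^*1$ minus its mean.

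Define an operator on $L^2_0(P)$, and its adjoint there, by

$$\Gamma s=\dot R(sp)/p,\qquad \Gamma^\dagger g=\dot R^*g-\int p\,\dot R^*g\,d\nu .$$

Fix $\gamma\in(0,1]$ with $\gamma\|\Gamma\|^2\le1$. By Lemma S1, such a $\gamma$ can be chosen from the graph and $b$ alone. Starting from $g_0=0$, put

$$g_{j+1}=g_j+\gamma\,\Gamma\varphi_j,\qquad \varphi_{j+1}=\varphi_0-\Gamma^\dagger g_{j+1}. \tag{6}$$

**Theorem 3** (*Efficient influence function*). *At any $p\in\mathcal N$, the EIF of $\mu$ in $\mathcal N$ is*

$$\varphi_{\rm eff}=(I-\Gamma)(I+\Gamma^\dagger-\Gamma)^{-1}\varphi_0 .$$

*Under Assumption 2, it is also the EIF in $\mathcal L$. Every $\varphi_j$ is a bounded influence function, and*

$$E(\varphi_j^2)-E(\varphi_{\rm eff}^2)=E\{(\varphi_j-\varphi_{\rm eff})^2\}\le(1-\gamma)^{2j}E(\varphi_0^2).$$

Each $\varphi_j$ is an explicit expression in finitely many integrals of $p$, so no operator has to be inverted in practice. The convolution and local asymptotic minimax theorems apply with variance $E(\varphi_{\rm eff}^2)$ (van der Vaart, 1998, Section 25.3).

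To attain this bound, we use cross-fitting (Chernozhukov et al., 2018). Split $n$ independent observations into a fixed number $K\ge2$ of folds, with sizes $n_k\sim n/K$ and empirical measures $\mathbb P_k$. Let $\widehat p_k$ be a density estimate computed without fold $k$. It need not satisfy any constraint of the graph. Run $J_n$ steps of (6) with $\widehat p_k$ in place of $p$, and call the results $\widehat g_k$ and $\widehat\varphi_k$. The estimator is

$$\widehat\mu=\sum_{k=1}^K\frac{n_k}{n}\Big\{\mu(\widehat p_k)-\int\widehat g_k\,R(\widehat p_k)\,d\nu+\mathbb P_k\widehat\varphi_k\Big\}.$$

The middle term corrects for the constraints that $\widehat p_k$ violates.

**Theorem 4** (*Efficiency of the debiased estimator*). *Let $p\in\mathcal N\cap\mathcal P_b$. Suppose that (1) every $\widehat p_k$ lies in $\mathcal P_b$; (2) $\|\widehat p_k-p\|_2=O_P(n^{-1/4}\delta_n)$ for some positive $\delta_n\to0$; and (3) $J_n\to\infty$ with $J_n=o\{\log(1/\delta_n)\}$. Then*

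$$\widehat\mu-\mu(p)=\frac1n\sum_{i=1}^n\varphi_{\rm eff}(X^{(i)})+o_P(n^{-1/2}).$$

*Thus $\widehat\mu$ is asymptotically normal and efficient in $\mathcal N$, and also in $\mathcal L$ under Assumption 2. The statistic $\sum_k(n_k/n)\mathbb P_k\widehat\varphi_k^2$ is consistent for $E(\varphi_{\rm eff}^2)$.*

Condition (2) is the usual $o_P(n^{-1/4})$ requirement. If the rate is faster by a power of $n$, then $J_n=\lceil\log\log n\rceil$ satisfies (3).

## 5 Analysis of a three-period adaptive design

Consider binary treatments $Z_i$ and bounded outcomes $Y_i$ with

$$Z_1\to Y_1\to Z_2\to Y_2\to Z_3\to Y_3 .$$

One hidden variable affects $(Y_1,Y_2)$ and another affects $(Y_2,Y_3)$. Treatment responds to the previous outcome and has no direct carry-over effect. This graph has several overlapping Verma constraints. Under intervention on the treatments, the law of $Y_i$ depends only on $z_i$, and $Y_1$ is independent of $Y_3$.

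Label sets of outcomes by their periods. By (4), $p$ is the product of the three treatment densities and

$$q=1+\theta_1+\theta_2+\theta_3+\theta_1\theta_3+\theta_{12}+\theta_{23}+\theta_{123}.$$

Here $\theta_B$ depends on $(y_i,z_i)_{i\in B}$ and integrates to zero in each $y_i$, $i\in B$. For binary outcomes, varying $\theta_{12}$ moves the interventional table of $(Y_1,Y_2)$ through exactly the fixed-margin family of Tong et al. (2025), with $(z_1,z_2)$ as covariates. By Theorem 2, the tangent space is the sum of the treatment scores and the functions

$$\{(1+\theta_3)\psi_1+\psi_2+(1+\theta_1)\psi_3+\psi_{12}+\psi_{23}+\psi_{123}\}/q .$$

For an explicit comparison, let $\mu$ be the mean of $Y_3$ under treatment in all periods. Suppose that the six variables happen to be independent, with fair treatments and $\operatorname{var}(Y_3)=\sigma^2$. The g-formula has influence function $\varphi_0=8Z_1Z_2Z_3(Y_3-\mu)$, with variance $8\sigma^2$. No ordinary conditional independence of the graph involves $Y_3$, so those constraints give no improvement. Taking $\nu=P$ makes $\theta=0$, and $\varphi_0$ is then orthogonal to every $\mathcal H_S$ except that of $S=\{Y_3\}$. Hence $\varphi_{\rm eff}=2Z_3(Y_3-\mu)$, with variance $2\sigma^2$.

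## 6 Discussion

We have obtained the tangent space, the EIF and an efficient estimator for an arbitrary DAG with hidden variables. The graph fixes the margins of each intrinsic kernel, and the hidden variables can move the remaining association in a dense set of directions. Under latent positivity, the existence of the hidden variables therefore carries no first-order information beyond the Verma constraints.

The results have three limitations. Assumption 1 excludes unbounded density ratios, such as those of correlated Gaussian variables. Theorem 4 requires an estimate of the full joint density, which is demanding in high dimensions, and we have not studied finite-sample performance. Finally, Theorem 1 is proved only for finite state spaces; Theorems 2–4 use the additive coordinates $\theta$ and have no such restriction.

## Supplementary Material

Throughout, $C$ denotes a constant that depends only on the graph, $b$ and the elementary maps involved.

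### S1 Elementary maps

**Lemma S1.** *For elementary $\Phi$, $p,p'\in\mathcal P_b$ and $1\le r\le\infty$,*

$$\|\Phi(p)\|_\infty\le C,\qquad\|\Phi(p')-\Phi(p)\|_r\le C\|p'-p\|_r,$$
$$\|\Phi(p')-\Phi(p)-\dot\Phi_p(p'-p)\|_r\le C\|p'-p\|_{2r}^2 .$$

*If $\Xi_p$ is any of $\dot\Phi$, $\dot\Phi^*$, $\Gamma$, $\Gamma^\dagger$ evaluated at $p$, then*

$$\|\Xi_pf\|_r\le C\|f\|_r,\qquad\|(\Xi_{p'}-\Xi_p)f\|_2\le C\|f\|_\infty\|p'-p\|_2 .$$

*Proof.* Use induction on the expression for $\Phi$. Each $M_B$ is a linear contraction on $L^r$. Writing $\Delta$ for the increment from $p$ to $p'$, a product adds the remainder $\Delta\Phi_1\Delta\Phi_2$, and a reciprocal adds $(\Delta\Phi)^2/\{\Phi(p)^2\Phi(p')\}$. Hölder's inequality bounds both.

Each $\Xi_p$ is a finite sum of compositions of operators $M_B$ and multiplications by elementary maps. This gives the first operator bound. The second follows by changing one multiplier at a time. ∎

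### S2 Proof of Proposition 1

Call a family of integrable functions $f_A$, indexed by the reachable sets, *consistent* if

- (K1) $f_\emptyset=1$, and $f_A$ depends only on $x_{\bar A}$;
- (K2) $M_hf_A=f_{A\setminus h}$ for $h\in H(A)$;
- (K3) $f_A$ is the product of $f_D$ over the districts $D$ of $A$.

For such a family, (K1) and (K2) give

$$\Pi_Sf_S=\sum_{B\subseteq H(S)}(-1)^{|B|}f_{S\setminus B}. \tag{S1}$$

**Lemma S2.** *The families (1) and (4) are consistent. If a consistent family has $f_V=p\in\mathcal P$, then $Q_\rho(p)=f_A$ for every route $\rho$ ending at $A$. In particular, $p\in\mathcal N$.*

*Proof.* For (1), property (K2) holds because $x_h$ occurs only in $k_h$. Property (K3) holds because different districts involve disjoint sets of hidden variables.

For (4), only (K2) needs proof, and we use induction on $|A|$. If $A$ is disconnected, only the factor whose district contains $h$ depends on $x_h$, and the inductive hypothesis applies to that factor. If $A=S$ is intrinsic, apply $M_h$ to (4). The term $\theta_S$ vanishes. For nonempty $B$ not containing $h$, the terms for $B$ and $B\cup\{h\}$ cancel. Only $F_{S\setminus h}$ remains.

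For the second assertion, use induction along the route. A removal is covered by (K2). For a district step from $A$, (K2) and (K3) give

$$M_{A_{>v}}f_A=f_{A_{\le v}}=\prod_{D'\text{ district of }A}f_{D'_{\le v}} .$$

The left side is positive, so no factor vanishes. For $v\in D$, the ratio in (2) is therefore $f_{D_{\le v}}/f_{D_{<v}}$. These ratios telescope to $f_D$. ∎

We next prove (5). Fix $p\in\mathcal P_b$, and write $f\approx f'$ when $\|f-f'\|_2\le C\sum_\rho\|C_\rho(p)\|_2$. All functions below are uniformly bounded, and all denominators are bounded away from zero. Hence $\approx$ is preserved by sums, products, quotients and integration.

If $\rho$ ends at $A$, then

$$M_AQ_\rho=1,\qquad Q_\rho=\prod_DQ_{\rho D}.$$

The first identity follows by integrating (2) from the largest vertex downward, and the second by telescoping. When $A$ is connected, we read $\rho A$ as $\rho$, which agrees with (2).

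*Step 1: removals commute with district steps.* Let $\pi$ be a sequence of successive removals from $A$, and let $\pi_D$ be its subsequence in the district $D$. Then

$$Q_{\rho\pi}\approx\prod_DQ_{\rho D\pi_D}. \tag{S2}$$

This follows by induction on the length of $\pi$. When $h$ is removed, each factor from a district not containing $h$ is $\approx$ a function free of $x_h$, by the definition of $C_\rho$.

Let $h\in H(A)$, let $D'$ be a district of $A\setminus h$, and let $D$ be the district of $A$ containing $D'$. For $v\in D'$, apply (S2) to the numerator and denominator of the $v$th ratio defining $Q_{\rho hD'}$. All factors except the one for $D$ cancel. Multiplying over $v\in D'$ gives

$$Q_{\rho hD'}\approx Q_{\rho DhD'}, \tag{S3}$$

where the removal of $h$ on the right is omitted if $h\notin D$.

*Step 2: all routes to a set agree.* We first record a graphical fact. Suppose that $A=A_0,\dots,A_m=S$ is a sequence of steps, with $S$ connected and nonempty. Then $S$ can also be reached from any $A'$ with $S\subseteq A'\subseteq A$. Indeed, consider the district of $A_i\cap A'$ containing $S$. As $i$ increases by one, this set either stays the same or changes by one removal and at most one district step.

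We claim that any two continuations of a route $\rho$ from $A$ to such an $S$ give kernels related by $\approx$. Use induction on $|A|$, the case $A=S$ being trivial. After their first steps, both continuations can be extended to a common set containing $S$, with kernels related by $\approx$. This is because two removals commute, two district steps must coincide, and a removal and a district step are reconciled by (S3). Continue from the common set to $S$, using the graphical fact. The inductive hypothesis, applied after each of the two first steps, proves the claim. Disconnected endpoints follow by taking products.

*Step 3: reconstruction.* Choose one kernel $Q_A$ for each reachable $A$. By Step 2, this family satisfies (K1)–(K3), and hence (S1), up to $\approx$. Comparing (S1) with (4), induction on $|A|$ gives $Q_A\approx F_A\{\theta(p)\}$. The case $A=V$ is (5).

It follows that $p=F_V\{\theta(p)\}$ on $\mathcal N$. Conversely, let $\theta\in\Theta$. By (K2), $p=F_V(\theta)$ integrates to one. Lemma S2 gives $p\in\mathcal N$ and $Q_A(p)=F_A(\theta)$. Then (S1) and (4) give $\theta(p)=\theta$. ∎

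### S3 Proof of Theorem 1

We apply the convex duality behind mixed parametrizations (Barndorff-Nielsen, 1978) one vertex at a time. Let the block $\theta^{(v)}$ collect the $\theta_S$ with $\max S=v$. All these sets lie in $D_v$.

By induction in (4), each monomial of $F_A$ is a product of $\theta_S$ over pairwise disjoint sets $S\subseteq A$. Hence $F_{D_v}$ is affine in $\theta^{(v)}$ and involves no later block. When $\theta^{(v)}=0$, it is free of $x_v$. By (K2),

$$F_{D_v}=F_{D_v\setminus v}+L_v\theta^{(v)},\qquad M_vL_v=0,$$

where the linear map $L_v$ depends polynomially on the earlier blocks.

Every district of $V$ is some $D_v$. Together with Lemma S2, this shows that $\theta\in\Theta$ exactly when all $F_{D_v}$ are positive. Fix earlier blocks with $F_{D_w}>0$ for all $w<v$. The districts of $D_v\setminus v$ are among these $D_w$, so

$$O_v=\{\xi:F_{D_v\setminus v}+L_v\xi>0\}$$

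is an open convex set containing zero. In particular, any admissible initial blocks can be completed by zeros to a point of $\Theta$.

The map $L_v$ is injective. Suppose that $L_v\xi=0$, and complete the blocks $\theta^{(v)}=0$ and $\theta^{(v)}=\xi$ by zeros. For both completions, $F_V=F_{\{1,\dots,v\}}$, which depends on $\theta^{(v)}$ only through $F_{D_v}$. The two densities are equal, so $\xi=0$ by Proposition 1. Since $F_{D_v}$ integrates to one on a finite space, injectivity also shows that $O_v$ is bounded.

On $O_v$, consider $G(\xi)=\int F_{D_v}\log F_{D_v}\,d\nu$. Its gradient is $L_v^*\log F_{D_v}=\lambda^{(v)}$, and its Hessian $L_v^*F_{D_v}^{-1}L_v$ is positive definite. For any vector $\ell$, the function $G(\xi)-\langle\ell,\xi\rangle$ has a unique minimizer on the closure of $O_v$. At a boundary point, its derivative toward zero is $-\infty$, so the minimizer is interior. Thus $\nabla G$ maps $O_v$ bijectively onto the whole block space.

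The map $\theta\mapsto\lambda$ is therefore a bijection from $\Theta$ onto $\mathcal H$. It is analytic, and its Jacobian is block triangular with nonsingular diagonal blocks. The analytic inverse function theorem and Proposition 1 complete the proof. ∎

### S4 Proof of Theorem 2

*Part (a).* Write $\dot F\psi=\sum_Sw_S\psi_S$. The operators $\dot F:\mathcal H\to L^2(\nu)$ and $\dot\theta:L^2(\nu)\to\mathcal H$ are bounded, and $\dot R=I-\dot F\dot\theta$.

For bounded $\psi$, Proposition 1 shows that $p_t=F_V\{\theta(p)+t\psi\}$ is a path in $\mathcal N$ with $\theta(p_t)=\theta(p)+t\psi$. Its score is $\dot F\psi/p$. Differentiating with Lemma S1 gives

$$\dot\theta\dot F\psi=\psi,\qquad\int\dot F\psi\,d\nu=0 .$$

Bounded elements are dense in $\mathcal H$, because $\Pi_S$ preserves boundedness. Both identities therefore hold on all of $\mathcal H$. It follows that $\dot F$ is injective and that $\Gamma$ is a bounded idempotent on $L_0^2(P)$ with kernel $\mathcal T$. In particular, $\mathcal T$ is closed, and the scores just constructed form a dense linear subspace of it.

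Conversely, any path in $\mathcal N$ has $R(p_t)=0$. Lemma S1 with $r=1$ then gives $\dot R(sp)=0$, so $s\in\mathcal T$.

*Part (b).* Put $\Gamma_\rho s=\dot C_\rho(sp)$, an operator from $L^2_0(P)$ to $L^2(\nu)$. Its adjoint has range $\Lambda_\rho$. It annihilates the score of every path in $\mathcal N$, so $\Lambda_\rho\subseteq\mathcal T^\perp$.

Apply (5) to $p(1+ts)$, with $s$ bounded and of mean zero, and let $t\to0$. This gives $\|\Gamma s\|_2\le C\sum_\rho\|\Gamma_\rho s\|_2$, which extends by density to $L^2_0(P)$. The map $(\Gamma_\rho s)_\rho\mapsto\Gamma s$ is thus well defined and bounded. Extend it continuously to the closure of its domain, and by zero on the orthocomplement. We obtain $\Gamma=\sum_\rho B_\rho\Gamma_\rho$ with bounded operators $B_\rho$.

Taking adjoints shows that the range of $\Gamma^\dagger$ lies in $\sum_\rho\Lambda_\rho$. Since $\Gamma^\dagger$ is idempotent, its range is closed and equals $(\ker\Gamma)^\perp=\mathcal T^\perp$.

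*Part (c).* Call $\psi\in\mathcal H_S$ a *product* if $\psi=\prod_{v\in\bar S}a_v(x_v)$, where each $a_v$ is bounded and $M_ha_h=0$ for $h\in H(S)$. Finite sums of products are dense in $\mathcal H_S$, as one sees by applying $\Pi_S$ to indicators of rectangles.

*Step 1: distributing a product over the mechanisms.* Every product can be written as

$$\psi=\prod_{v\in S}f_v(x_v,x_{\mathrm{pa}(v)}),\qquad f_v\text{ bounded},\quad M_vf_v=0. \tag{S4}$$

To see this, let $e_v(x_v)$ be a centered indicator of a set with measure in $(0,1)$. Both $e_v$ and $1/e_v$ are bounded. Start with $f_v=a_v$ for $v\in H(S)$ and $f_v=e_v$ for the other $v\in S$. Each $w\in\bar S\setminus H(S)$ has a child in $S$. Choose one, and multiply its factor by $a_w/e_w$ if $w\in S$, or by $a_w$ if $w\notin S$. This gives (S4).

*Step 2: moving an association with its margins fixed.* Take products $\psi_j\in\mathcal H_{S_j}$, $j=1,\dots,m$, with factors $f_{jv}$. For each $j$, choose a spanning tree of the connected set $S_j$. Give each edge of each tree its own independent uniform sign, and append that sign to a hidden parent shared by the endpoints. The enlarged hidden variables are still mutually independent.

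Let $\sigma_{jv}$ be the product of the signs of tree $j$ at $v$, with empty product 1. A nonempty proper subset of $S_j$ has a tree edge leaving it. Hence, for $B\subseteq S_j$,

$$E\prod_{v\in B}\sigma_{jv}=\mathbf 1(B=\emptyset\text{ or }B=S_j). \tag{S5}$$

For $t\in\mathbb R^m$, choose numbers $t_{jv}$ of modulus $|t_j|^{1/|S_j|}$ with $\prod_{v\in S_j}t_{jv}=t_j$. Define

$$k_v^t=k_v+\mathbf 1_{\Omega_v}\sum_{j:\,v\in S_j}t_{jv}\,\sigma_{jv}\,f_{jv}.$$

This function depends only on $x_v$ and the parents of $v$, and it integrates to one in $x_v$. By Assumption 2, it is nonnegative for small $t$. Substituting it in (1), expanding, and applying (S5) gives

$$q_A^t=\sum_{\mathcal J}\Big(\prod_{j\in\mathcal J}t_j\psi_j\Big)\,r^A_{\cup_{j\in\mathcal J}S_j},\qquad r_B^A=E\Big(\prod_{v\in B}\mathbf 1_{\Omega_v}\prod_{v\in A\setminus B}k_v\Big). \tag{S6}$$

The sum runs over index sets $\mathcal J$ whose sets $S_j$ are pairwise disjoint and contained in $A$.

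We have $0\le r_B^A\le c^{-|B|}q_A$, and $q_A$ is bounded for reachable $A$ by Lemma S2. For such $A$, (S6) is therefore a polynomial in $t$ with bounded coefficients. In particular, $p_t=q_V^t$ lies in $\mathcal L$ and in a common $\mathcal P_{b'}$ for small $t$. Lemma S2 gives $\theta_S(p_t)=\Pi_Sq_S^t$.

*Step 3: triangularity.* Define a bounded operator $W$ on $\mathcal H$ by

$$(W\psi)_{S'}=\sum_{S\subseteq S',\ S\text{ intrinsic}}\Pi_{S'}\big(r_S^{S'}\psi_S\big).$$

Regard each $\psi_j$ as an element of $\mathcal H$ with one nonzero component. By (S6),

$$\theta(p_t)=\theta(p)+\sum_jt_jW\psi_j+O(|t|^2)\qquad\text{in }L^\infty. \tag{S7}$$

When the intrinsic sets are ordered by size, $W$ is block triangular. Its diagonal block at $S$ is the identity multiplied by $r_S^S=\Pr(\cap_{v\in S}\Omega_v)>0$. Hence $W$ has a bounded inverse.

Since $p_t=F_V\{\theta(p_t)\}$, taking all $t_j$ equal gives a path in $\mathcal L$ with score $\dot FW(\sum_j\psi_j)/p$. The sums $\sum_j\psi_j$ form a dense linear subspace of $\mathcal H$, so these scores form a dense linear subspace of $\mathcal T$. All scores of $\mathcal L$ lie in $\mathcal T$ by part (a).

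For finite state spaces, choose the $\psi_j$ to form a basis of $\mathcal H$. By (S7) and the inverse function theorem, $\theta(p_t)$ covers a neighborhood of $\theta(p)$. Proposition 1 gives the last assertion. ∎

### S5 Proof of Theorem 3

By Lemma S1, $\varphi_0$ is a gradient of $\mu$ along every path. By Theorem 2, the EIF is $\Pi\varphi_0$, where $\Pi$ is the orthogonal projection of $L^2_0(P)$ onto $\mathcal T$.

We compute $\Pi$ by the device of Kerzman and Stein (1978). The idempotent $I-\Gamma$ has range $\mathcal T$, and $\Gamma^\dagger$ has range $\mathcal T^\perp$. Therefore

$$\Pi(I+\Gamma^\dagger-\Gamma)=I-\Gamma .$$

The operator $\Gamma^\dagger-\Gamma$ is skew-adjoint, so $I+\Gamma^\dagger-\Gamma$ is invertible. This proves the formula.

By (6), $\varphi_j=(I-\gamma\Gamma^\dagger\Gamma)^j\varphi_0$. This function is bounded by Lemma S1. It differs from $\varphi_0$ by an element of $\mathcal T^\perp$, so it is an influence function.

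For $s\in\mathcal T^\perp$, the vector $s-\Gamma s$ lies in $\mathcal T$ and is orthogonal to $s$. Hence $E\{(\Gamma s)^2\}\ge E(s^2)$. The self-adjoint operator $I-\gamma\Gamma^\dagger\Gamma$ is thus the identity on $\mathcal T$, and its spectrum on $\mathcal T^\perp$ lies in $[0,1-\gamma]$. The stated identity and bound follow from Pythagoras' theorem. ∎

### S6 Proof of Theorem 4

Fix a fold and condition on its training data. Omit the index $k$ from the estimates, and write $J=J_n$. Induction in (6), using Lemma S1, gives a constant $C_1\ge1$ such that

$$\|\widehat g\|_\infty\le C_1^{J+1},\qquad\|\widehat\varphi-\varphi_J\|_2\le C_1^{J+1}\|\widehat p-p\|_2 .$$

Condition (3) implies $C_1^{J+1}\delta_n\to0$. Together with Theorem 3, this gives $\|\widehat\varphi-\varphi_{\rm eff}\|_2=o_P(1)$.

Holding $\widehat g$ fixed, define $\widetilde\mu(p')=\mu(p')-\int\widehat g\,R(p')\,d\nu$. Its centered gradient at $\widehat p$ is exactly $\widehat\varphi$. Since $R(p)=0$, we have $\widetilde\mu(p)=\mu(p)$. Lemma S1 with $r=1$, expanded around $\widehat p$, yields

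$$\big|\widetilde\mu(\widehat p)+P\widehat\varphi-\mu(p)\big|\le C(1+\|\widehat g\|_\infty)\|\widehat p-p\|_2^2=o_P(n^{-1/2}).$$

By the conditional Chebyshev inequality, $(\mathbb P_k-P)(\widehat\varphi-\varphi_{\rm eff})=o_P(n^{-1/2})$. Consequently,

$$\widetilde\mu(\widehat p)+\mathbb P_k\widehat\varphi-\mu(p)=\mathbb P_k\varphi_{\rm eff}+o_P(n^{-1/2}).$$

Averaging over the folds proves the expansion. An estimator that is asymptotically linear with the EIF is regular and efficient (van der Vaart, 1998, Lemma 25.23).

Finally, the conditional Markov inequality gives $\mathbb P_k(\widehat\varphi-\varphi_{\rm eff})^2=o_P(1)$. The law of large numbers and the Cauchy–Schwarz inequality then give $\mathbb P_k\widehat\varphi^2\to E(\varphi_{\rm eff}^2)$ in probability. ∎
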